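# Tilting Generators Made of Line Bundles on Symplectic Resolutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kaledin proved that conical symplectic resolutions carry tilting generators. We determine when some tilting generator is a sum of line bundles: this happens exactly for hypertoric varieties. More generally, a symplectic singularity has a noncommutative crepant resolution built from rank one modules if and only if it is hypertoric. We also classify the tilting generators made of line bundles. All have Koszul endomorphism algebras, and not all come from Kaledin's construction.

## 1. Introduction

A basic way to understand coherent sheaves on a variety is to replace them by modules over a noncommutative ring. The model is Beilinson's description of $\mathbb P^m$ by the line bundles $\mathcal O,\dots,\mathcal O(m)$. We work over $\mathbb C$ throughout.

**Definition 1.1.** A vector bundle $T$ on $X$ is a **tilting generator** if $\mathbb R\mathrm{Hom}(T,-)$ is an equivalence from $D^b(\mathrm{Coh}\,X)$ to the bounded derived category of finitely generated $\mathrm{End}(T)$-modules.

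A **noncommutative crepant resolution** (NCCR) of a normal Gorenstein domain $R$ is an algebra $\mathrm{End}_R(M)$, with $M\neq0$ reflexive, which is Cohen–Macaulay and has finite global dimension. It is **splitting** if $M$ is a sum of modules of rank one.

Kaledin [Kal3] constructed tilting generators on symplectic resolutions by quantization in characteristic $p$. Their endomorphism algebras are NCCRs. The construction says little about what the summands are.

The simplest answer occurs for hypertoric varieties, the Hamiltonian reductions of vector spaces by diagonalizable groups. There McBreen–Webster [MW] and Špenko–Van den Bergh [ŠV] obtain sums of line bundles. On $T^*\mathrm{Gr}(2,4)$, by contrast, Suter and Webster [SW] find four summands of rank two (see also [Tse]). They remark that generators made of line bundles are rare, and that on $T^*\mathbb P^m$ the only ones are Beilinson's.

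Our aim is to decide, for all symplectic singularities and all constructions at once, when line bundles suffice and which ones can be used.

**Theorem 1.2.** *The completed local ring of a symplectic singularity has a splitting NCCR if and only if it is isomorphic to the completion of an affine hypertoric variety at the origin. A conical symplectic singularity with this property at its vertex is itself an affine hypertoric variety.*

**Theorem 1.3.** *A conical symplectic resolution has a tilting generator which is a sum of line bundles if and only if it is a smooth hypertoric variety.*

In Picard rank one this leaves only $T^*\mathbb P^m\times\mathbb C^{2k}$. Among the varieties $T^*(G/P)$ it leaves only cotangent bundles of products of projective spaces, since the central fiber of a hypertoric variety is a union of toric varieties. The obstruction goes beyond K-theory, since line bundles span the K-theory of $T^*(G/B)$.

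The next theorem uses the circuits $\alpha$ of a hypertoric variety and their sizes $n_\alpha$, recalled in §4.1.

**Theorem 1.4.** *Let $X$ be a smooth hypertoric variety and $\mathcal S\subset\mathrm{Pic}\,X$ a finite set. Then $T_{\mathcal S}=\bigoplus_{\chi\in\mathcal S}\mathcal O(\chi)$ is a tilting generator if and only if*

1. *$|\langle\alpha,\chi-\chi'\rangle|<n_\alpha$ for all circuits $\alpha$ and all $\chi,\chi'\in\mathcal S$, and*
2. *$|\mathcal S|=\operatorname{rk}K_0(X)$.*

*In this case $\mathrm{End}(T_{\mathcal S})$ is Koszul.*

Together, Theorems 1.3 and 1.4 list every pair consisting of a conical symplectic resolution and a tilting generator made of line bundles. In §4.2 we give one which is not among Kaledin's.

The closest earlier characterization of hypertoric varieties is Namikawa's [Nam4], which assumes a symplectic resolution and a Hamiltonian action of a torus of half the dimension. We assume no Hamiltonian action, and Theorem 1.2 assumes no resolution. Results of a similar flavor are Achinger's characterization of toric varieties by Frobenius pushforwards [Ach] and Iyama–Nakajima's characterization of abelian quotient singularities [IN]. Tomonaga [Tom] classifies splitting NCCRs of toric singularities with class group of rank one.

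We do not describe the summands of higher rank which must appear in all other cases. It would be interesting to know what a bound on their ranks implies about $X$.

## 2. Preliminaries

### 2.1. Hypertoric varieties and their line bundles

Let $K\subset(\mathbb C^*)^N$ be a closed subgroup, possibly disconnected, with Lie algebra $\mathfrak k$ and character group $\Pi$. It acts on $V=T^*\mathbb C^N$, whose coordinates $x_i,y_i$ have weights $\beta_i,-\beta_i\in\Pi$. The moment map is $\mu=\sum x_iy_i\beta_i\colon V\to\mathfrak k^*$, and $\mu^{-1}(0)/\!\!/K$ is an **affine hypertoric variety**.

For a generic character $\theta$, the stack $[\mu^{-1}(0)^{ss}/K]$ is smooth and Deligne–Mumford. If $K$ is connected and acts freely on $V^{ss}$, it is a **smooth hypertoric variety**.

Put $Z=\sum_i[-\beta_i/2,\beta_i/2]\subset\Pi_{\mathbb R}$. For connected $K$, a **window** is a set $\Pi\cap(\delta+Z)$, where $\delta+Z$ has no lattice points on its boundary.

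**Proposition 2.1.** *The stack $[\mu^{-1}(0)^{ss}/K]$ has a tilting generator which is a sum of line bundles, and $\mu^{-1}(0)/\!\!/K$ has a splitting NCCR.*

*Proof.* For connected $K$ this is [ŠV, Th. 1.1], building on [HLS]. The line bundles are indexed by a window.

In general, push the generator $T^\circ$ for the identity component $K^\circ$ forward along the finite étale map $q$ between the two stacks. The result $T$ is a sum of characters of $K$. It is a tilting generator because $q^*T$ is a sum of copies of $T^\circ$.

Stabilizers are trivial outside the loci $x_i=y_i=0$, which have codimension two. So the stack maps isomorphically to the normal variety $\mu^{-1}(0)/\!\!/K$ over the complement of a subset of codimension two. By Grothendieck duality $\mathrm{End}(T)$ is Cohen–Macaulay. It is therefore the endomorphism algebra of the reflexive hull of $\Gamma(T)$. ∎

### 2.2. Terminalizations and their deformations

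Let $Y=\operatorname{Spec}R$ be a conical symplectic singularity of dimension $2n$. Thus $R$ is positively graded, and the symplectic form $\omega$ has weight $l>0$. Fix a projective $\mathbb Q$-factorial terminalization $\pi\colon X\to Y$, with smooth locus $U$. If $X$ is smooth, it is a **conical symplectic resolution**.

We use the following results of Namikawa [Nam1, Nam2, Nam3]; see also [Los, §2] and [LMM, Ch. 4–5].

**(a)** The $\mathbb C^*$-action lifts to $X$. The complement of $U$ has codimension at least 4, and $H^1(U,\mathcal O)=H^2(U,\mathcal O)=0$. The group $\Pi=\mathrm{Cl}(X)$ is finitely generated, and $c_1$ identifies $\Pi\otimes\mathbb C$ with $B=H^2(U,\mathbb C)$.

**(b)** There is a $\mathbb C^*$-equivariant flat Poisson deformation $\mathcal X\to B$ of $X$, where linear functions on $B$ have weight $l$. It is projective and birational over an affine cone $\mathcal Y\to B$ with central fiber $Y$. The map $\mathcal X\to\mathcal Y$ is an isomorphism over a dense open subset of $B$. Like $X$, the variety $\mathcal X$ is $\mathbb Q$-factorial and klt with trivial canonical bundle. Restriction identifies $\mathrm{Cl}(\mathcal X)$ with $\Pi$.

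**(c)** Let $\mathcal U$ be the smooth locus of $\mathcal X\to B$, with relative symplectic form $\omega_{\mathcal U}$. The period map is the identity of $B$. That is, if $\lambda_j\in\Pi$ form a basis of $B$ with dual coordinates $t_j$, then
$$[\omega_{\mathcal U}]=\sum_j t_j\,c_1(\mathcal O(\lambda_j))\tag{2.1}$$
in relative de Rham cohomology over each infinitesimal neighborhood of $0\in B$.

The divisorial sheaves $\mathcal O(\chi)$ on $X$ and $\mathcal X$ are Cohen–Macaulay [KM, Cor. 5.25]. In particular $\mathcal O_{\mathcal X}(\chi)$ is flat over $B$ and restricts to $\mathcal O_X(\chi)$.

The next lemma is Kaledin's semismallness [Kal2]. We recall the argument because $X$ may be singular.

**Lemma 2.2.** *The fiber of $\pi$ over a point of codimension $c$ has dimension at most $c/2$.*

*Proof.* Let $F$ be the closure of a component of the fiber, of relative dimension $d$. Then $\dim F=2n-c+d$. There are finitely many symplectic leaves [Kal2], so one of them, $S\subset X$, contains the general point of $F$.

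Reflexive forms on klt varieties pull back functorially along all morphisms [Keb]. The pullback of $\omega$ to $S$ is the symplectic form of $S$, because Hamiltonian vector fields lift to a functorial resolution, where the identity $\iota_{H_f}\omega=df$ persists.

By functoriality, the restriction of this form to $F$ is generically pulled back from $\pi(F)$. So the $d$-dimensional kernel of $d\pi|_{TF}$ is orthogonal to $TF$ in $TS$. Hence $d\le 2n-\dim F=c-d$. ∎

**Lemma 2.3.** *A line bundle on $X$ of degree zero on all curves in $\pi^{-1}(0)$ is trivial. Hence a class $\ell\in B$ of degree zero on these curves is zero.*

*Proof.* The $\mathbb C^*$-action specializes every complete curve into $\pi^{-1}(0)$, so the bundle is numerically trivial over $Y$. By the base point free theorem it comes from $Y$, and $\mathrm{Pic}\,Y=0$. The second claim follows because $B=\mathrm{Pic}(X)\otimes\mathbb C$ and the degree pairing is rational. ∎

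### 2.3. Symplectic singularities as torus reductions

Consider the Cox ring [ADHL] of the deformation,
$$\mathbf A=\bigoplus_{\chi\in\Pi}\mathbf A_\chi,\qquad \mathbf A_\chi=\Gamma(\mathcal X,\mathcal O(\chi)).$$
It is a normal domain, finitely generated by [BCHM], and the group $K=\mathrm{Hom}(\Pi,\mathbb C^*)$ acts on it. We regard $\mathfrak k=B^*$ as a subspace of $\mathbf A_0$.

Put $P=\operatorname{Spec}_{\mathcal X}\bigoplus_\chi\mathcal O(\chi)$. This is the semistable locus in $\operatorname{Spec}\mathbf A$ for an ample class $\theta$, and its complement has codimension at least two. We have $\mathcal X=P/K$. The group $K$ acts on $P$ with finite stabilizers, and freely on the preimage $P^\circ$ of $\mathcal U$. After passing to a finite cover of $\mathbb C^*$, the conical action lifts to $\mathbf A$ and commutes with $K$.

**Lemma 2.4.** *The lift can be chosen so that $\mathbf A$ is positively graded.*

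*Proof.* Let $\mathfrak m$ be the sum of the positive degree part of $\mathbf A_0$ and all $\mathbf A_\chi$ with $\chi\ne0$. This is an ideal. Otherwise we would have $fg=1$ with $f\in\mathbf A_\chi$ and $\chi\ne0$, and $f$ would trivialize $\mathcal O(\chi)$.

Choose finitely many generators of $\mathbf A$ in $\mathfrak m$ which are homogeneous for $K\times\mathbb C^*$. No nonconstant monomial in them is invariant under $K^\circ\times\mathbb C^*$, since a power of it would be a nonzero constant in $\mathfrak m$. So their weights lie in an open half-space, and a suitable cocharacter gives the grading. ∎

We use this grading from now on, rescaling $l$ accordingly. Its ideal of positive degree elements is $\mathfrak m$. The following is a version for several line bundles of Kaledin's moment systems [Kal1].

**Proposition 2.5.** *There is a $K$-invariant symplectic form $\Omega$ of weight $l$ on $P^\circ$ for which $P^\circ\to B=\mathfrak k^*$ is a moment map, and which reduces to $\omega_{\mathcal U}$. Thus $\mathbf A=\mathbb C[P^\circ]$ has a Poisson bracket of degree $-l$, and $t\in\mathfrak k$ acts on $\mathbf A$ by $\{t,-\}$.*

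Here and below we suppress signs that depend only on conventions.

*Proof.* Since $H^1(U,\mathcal O)=0$, the identity (2.1) already holds in $\mathbb H^2(\Omega^{\ge1}_{\mathcal U/B})$ over each infinitesimal neighborhood.

It then holds in this group on $\mathcal U$ itself. Indeed, $\mathcal X\setminus\mathcal U$ has codimension at least 4, so for $q\le1$ the module $\bigoplus_kH^q(\mathcal U,\mathfrak k^k\Omega^p_{\mathcal U/B})$ is finitely generated over the Rees algebra of the ideal $(\mathfrak k)\subset\mathbf A_0$. Its $k$-th term therefore vanishes in weight $l$ for $k\gg0$.

In Čech terms, there are local relative 1-forms $\eta_a$ with
$$d\eta_a=\omega_{\mathcal U},\qquad \eta_a-\eta_b=\sum_j t_j\,d\log g^j_{ab},$$
where the $g^j_{ab}$ are transition functions of $\mathcal O(\lambda_j)$. Let $z_{j,a}$ be the corresponding fiber coordinates on $P^\circ$. The forms $\eta_a+\sum_jt_j\,d\log z_{j,a}$ glue to a $K$-invariant relative 1-form on $P^\circ$.

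As $H^1(\mathcal U,\mathcal O)=0$, this lifts to a $K$-invariant absolute 1-form $\eta$. Replace $\eta$ by its component of weight $l$, and put $\Omega=d\eta$.

If $\xi_t$ is the vector field of $t\in\mathfrak k$, then $\eta(\xi_t)=t$, so $\iota_{\xi_t}\Omega=-dt$. On the fibers over $B$, the form $\Omega$ is the pullback of $\omega_{\mathcal U}$. A vector in the kernel of $\Omega$ is thus tangent to a fiber, hence equal to some $\xi_t$, hence zero. ∎

We also need the graded form of Weinstein's splitting theorem.

**Lemma 2.6.** *There is a $K\times\mathbb C^*$-equivariant isomorphism of Poisson algebras $\mathbf A\cong\mathbb C[V]\otimes\mathbf A'$, where $V=T^*\mathbb C^N$ with a diagonal action, and the graded maximal ideal of $\mathbf A'$ satisfies $\{\mathfrak m',\mathfrak m'\}\subset\mathfrak m'$.*

*Proof.* If $\{\mathfrak m,\mathfrak m\}\not\subset\mathfrak m$, there are bihomogeneous $x,y\in\mathfrak m$ with $\{x,y\}=1$. Their degrees are positive with sum $l$. So the commuting derivations $\{x,-\}$ and $\{y,-\}$ have negative degree, and are locally nilpotent. They have slices $y$ and $-x$. Hence $\mathbf A$ is the tensor product of $\mathbb C[x,y]$ with their common kernel, and we conclude by induction on dimension. ∎

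## 3. Line bundles on symplectic resolutions

### 3.1. General procedure

We must show that $\mathbf A'=\mathbb C$. The main step is to prove that the moment map is decomposable, meaning $\mathfrak k\subset\mathfrak m^2$. If it were not, all the simple modules of the noncommutative resolution at the origin would deform in one direction $\ell\in B$. The curves in $\pi^{-1}(0)$ will rule this out.

Let $P_0\subset P$ be the fiber over $0\in B$, and put $\mathfrak X=[P_0/K]$. This is a Deligne–Mumford stack with coarse space $X$, on which each $\mathcal O(\chi)$ is a line bundle. It is Cohen–Macaulay and agrees with $X$ over $U$, so its canonical bundle is trivial. If $X$ is smooth, then $\mathfrak X=X$.

Both Theorems 1.2 and 1.3 will be reduced to the following hypothesis.

> **(∗)** There are distinct $\chi_1,\dots,\chi_r\in\Pi$, with $r\geq1$, such that the bundle $T=\bigoplus_i\mathcal O(\chi_i)$ on $\mathfrak X$ has $\mathrm{Ext}^{>0}(T,T)=0$, and $\Lambda=\mathrm{End}(T)$ has finite global dimension.

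Under (∗), write $\Psi=\mathbb R\mathrm{Hom}(T,-)$ and $\Theta=-\otimes^{\mathbb L}_\Lambda T$. Then $\Psi\Theta\cong\mathrm{id}$, and $\Theta$ takes values in perfect complexes. The next lemma is the usual Calabi–Yau argument, as in [BKR].

**Lemma 3.1.** *Assume (∗). Let $E$ be a coherent sheaf on $\mathfrak X$ with proper support, $\mathrm{End}(E)=\mathbb C$ and $\mathrm{Hom}(T,E)\ne0$. Then $E\cong\Theta\Psi E$. Moreover $P\to B$ is smooth, and $\Omega$ extends to a symplectic form on $P$.*

*Proof.* In the triangle $\Theta\Psi E\to E\to E'$ we have $\Psi E'=0$. The complex $\Theta\Psi E$ is perfect with proper support, so Serre duality gives
$$\mathrm{Hom}(E',\Theta\Psi E[1])\cong\mathrm{Hom}(\Theta\Psi E,E'[2n-1])^*=0.$$
The triangle splits. Since $E$ is indecomposable and $\Psi E\ne0$, we get $E'=0$.

Apply this to the restriction of $\mathcal O(\chi_1)$ to the residual gerbe of a closed point. That sheaf is perfect, so $\mathfrak X$ is smooth at the point. Thus the flat map $P\to B$ is smooth along $P_0$. The image in $\mathcal X$ of its non-smooth locus is closed, $\mathbb C^*$-stable and disjoint from $X$, hence empty.

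Finally, $P\setminus P^\circ$ has codimension at least two, so $\Omega$ extends and remains nondegenerate. ∎

### 3.2. From modules to line bundles

**Proposition 3.2.** *If the completion $\hat R$ at the origin has a splitting NCCR, then (∗) holds.*

*Proof.* Since $R$ has rational singularities, $\mathrm{Cl}(R)\to\mathrm{Cl}(\hat R)$ is bijective [Fle]. After discarding repeated summands, the NCCR is therefore the completion of a graded NCCR $\mathrm{End}_R(\bigoplus M_i)$, with the $M_i$ of rank one and pairwise non-isomorphic.

Let $\chi_i$ be the class of $(\pi^*M_i)^{\vee\vee}$. For $F=\mathcal O_X(\chi_j-\chi_i)$, the reflexive hull of $\pi_*F$ is the Cohen–Macaulay module $\mathrm{Hom}_R(M_i,M_j)$. It suffices to show that each $\pi_*F$ is reflexive and that $R^k\pi_*F=0$ for $k>0$.

Suppose not. Localize $Y$ at a generic point $y$ of the locus where this fails for some $i,j$. Let $c\ge2$ be the codimension of $y$, let $E=\pi^{-1}(y)$, and put $d=\lfloor c/2\rfloor$. By Lemma 2.2, coherent cohomology vanishes above degree $d$. By local duality,
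$$H^k_E(F)\ \text{ is Matlis dual to }\ H^{c-k}(F^\vee).\tag{3.1}$$

*The case $c=2$.* Here $\pi$ is the minimal resolution of a rational double point. By [AV], each $\mathcal O(\chi_j)$ is globally generated and $H^1(\mathcal O(-\chi_i))=0$. Hence $H^1(F)=0$, and likewise $H^1(F^\vee)=0$. By (3.1) we have $H^1_E(F)=0$, so $\pi_*F$ is reflexive.

*The case $c\ge3$.* By the choice of $y$, the cohomology of $F$ on $X\setminus E$ is that of $\mathrm{Hom}_R(M_i,M_j)$ on the punctured spectrum. It vanishes in degrees $1,\dots,c-2$. By (3.1), $H^k_E(F)=0$ for $k<c-d$, and $c-d\ge2$. Hence $\pi_*F$ is reflexive, and $H^k(F)=0$ for $0<k<c-d$.

This leaves only $H^d(F)$ when $c=2d\ge4$. If $B=0$, then $\pi$ is an isomorphism and there is nothing to prove. Otherwise restrict $\mathcal X\to\mathcal Y$ to a general line through $0\in B$, with coordinate $s$, and localize at $y$. Let $F'$ be the extension of $F$. We have an exact sequence
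$$0=H^{d-1}(F)\to H^d(F')\xrightarrow{\ s\ }H^d(F')\to H^d(F)\to H^{d+1}(F')=0.$$
By (b), $H^d(F')$ is killed by a power of $s$. So it vanishes, and so does $H^d(F)$.

Both cases contradict the choice of $y$. ∎

### 3.3. An obstruction to deforming complexes

Assume (∗), so that $\mathfrak X$ is smooth. Let $\mathfrak Z\subset\mathfrak X$ be the fiber over $0\in Y$, and fix $\ell\in B\setminus\{0\}$.

By [KV] there is a finite flat cover $g\colon W\to\mathfrak X$ with $W$ smooth and quasi-projective. When $X$ is smooth, take $W=X$. For a perfect complex $E$ supported on $\mathfrak Z$, put
$$D_\ell(E)=\deg\bigl(\mathrm{ch}_{2n-1}(g^*E)\cdot g^*\ell\bigr).$$
This is computed on a smooth compactification of $W$, with $g^*E$ extended by zero.

The number $D_\ell$ is additive in triangles. If $E$ is a line bundle on an integral curve in $\mathfrak Z$, with image $C\subset X$, then $D_\ell(E)$ is a positive multiple of $\ell\cdot C$.

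Let $\mathfrak X'$ be the restriction of $[P/K]$ to the line $\{s\ell\}\subset B$, and let $\mathfrak X_\varepsilon\subset\mathfrak X'$ be given by $s^2=0$. The next lemma is an instance of the semiregularity principle of Bloch and Buchweitz–Flenner [BF].

**Lemma 3.3.** *If $E$ is the restriction of a bounded complex $\tilde E$ of vector bundles on $\mathfrak X_\varepsilon$, then $D_\ell(E)=0$.*

*Proof.* The bundle $\mathcal F=\Omega^1_{\mathfrak X'}|_{\mathfrak X}=\Omega^1_{\mathfrak X_\varepsilon}|_{\mathfrak X}$ is an extension
$$0\to\mathcal O\,ds\to\mathcal F\to\Omega^1_{\mathfrak X}\to0.$$
We first claim that
$$ds\wedge c_1(\ell)=0\quad\text{in }H^1(\mathfrak X,\textstyle\bigwedge^2\mathcal F).\tag{3.2}$$

Cover the preimage of the line in $P$ by $K$-stable affine open sets. On them choose $K$-invariant 1-forms $\gamma_a$ with $\gamma_a(\xi_t)=\langle\ell,t\rangle$. The cocycle $\gamma_a-\gamma_b$ represents $c_1(\ell)$.

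Over the line we have $\iota_{\xi_t}\Omega=-\langle\ell,t\rangle ds$. So the forms $\Omega-ds\wedge\gamma_a$ are invariant and killed by every $\iota_{\xi_t}$, and they descend to local 2-forms on $\mathfrak X'$. Up to sign, their coboundary is $ds\wedge(\gamma_a-\gamma_b)$. This proves (3.2).

The Atiyah class of $\tilde E$ gives a morphism $\tilde a\colon E\to E\otimes\mathcal F[1]$ lifting the Atiyah class $a\colon E\to E\otimes\Omega^1_{\mathfrak X}[1]$. Since $E$ is supported on $\mathfrak Z$, taking the trace gives a class
$$\operatorname{tr}(\tilde a^{2n-1})\in H^{2n-1}_{\mathfrak Z}(\mathfrak X,\textstyle\bigwedge^{2n-1}\mathcal F).$$
Multiply it by (3.2) and use the isomorphism $ds\wedge-\colon\Omega^{2n}_{\mathfrak X}\to\bigwedge^{2n+1}\mathcal F$. We obtain
$$\operatorname{tr}(a^{2n-1})\wedge c_1(\ell)=0\quad\text{in }H^{2n}_{\mathfrak Z}(\mathfrak X,\Omega^{2n}).$$
Pull this class back to $W$ and integrate over the compactification. The result is $\pm(2n-1)!\,D_\ell(E)$. ∎

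### 3.4. The moment map is decomposable

**Proposition 3.4.** *If (∗) holds, then $\mathfrak k\subset\mathfrak m^2$.*

*Proof.* The bundle $T$ extends to $[P/K]$, where its endomorphism algebra is
$$\tilde\Lambda=\bigoplus_{i,j}\mathbf A_{\chi_j-\chi_i}.$$
By (∗), base change and the graded Nakayama lemma, $\tilde\Lambda$ is free over $\mathbb C[B]$ with central fiber $\Lambda$. By Lemma 2.4, $\Lambda$ is nonnegatively graded with degree zero part $\mathbb C^r$. So its simple modules supported at $0\in Y$ are the $r$ one-dimensional modules $S_1,\dots,S_r$.

Suppose $\mathfrak k\not\subset\mathfrak m^2$. Then some $K$-invariant functional $v$ on $\mathfrak m/\mathfrak m^2$ has nonzero restriction $\ell\in\mathfrak k^*=B$. It defines a ring homomorphism
$$\phi\colon\mathbf A\to\mathbb C[\varepsilon]/(\varepsilon^2),\qquad\phi(f)=\varepsilon\,v(f)\quad\text{for }f\in\mathfrak m,$$
which kills $\mathbf A_\chi$ for all $\chi\ne0$.

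Since the $\chi_i$ are distinct, $\phi$ kills the off-diagonal entries of $\tilde\Lambda$. Hence, for each $i$, the map $(f_{jk})\mapsto\phi(f_{ii})$ is a ring homomorphism. It makes $\mathbb C[\varepsilon]$ a module $\tilde S_i$ over
$$\Lambda_\varepsilon=\tilde\Lambda\otimes_{\mathbb C[B]}\mathbb C[\varepsilon],$$
where $t\in\mathfrak k$ maps to $\varepsilon\langle\ell,t\rangle$. This module is a flat deformation of $S_i$.

As $S_i$ has finite projective dimension, so does $\tilde S_i$. Tensoring a finite projective resolution with $T|_{\mathfrak X_\varepsilon}$ gives a bounded complex of vector bundles extending $\Theta S_i$. By Lemma 3.3, $D_\ell(\Theta S_i)=0$ for every $i$.

Now let $C\subset\pi^{-1}(0)$ be an irreducible curve, and let $E$ be the restriction of $\mathcal O(\chi_1)$ to its reduced preimage in $\mathfrak X$. By Lemma 3.1, $E\cong\Theta\Psi E$. The cohomology modules of $\Psi E$ have finite length, with composition factors among the $S_i$. By additivity $D_\ell(E)=0$, so $\ell\cdot C=0$. Lemma 2.3 gives $\ell=0$, a contradiction. ∎

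### 3.5. Summary

**Theorem 3.5.** *If (∗) holds, then $\operatorname{Spec}\mathbf A$ is a symplectic vector space $V$ on which $K$ acts faithfully and linearly, and $V\to B$ is the quadratic moment map $\mu$. Hence*
$$Y\cong\mu^{-1}(0)/\!\!/K,\qquad X\cong\mu^{-1}(0)^{ss}/K,$$
*compatibly with the symplectic forms.*

*Proof.* Write $\mathbf A=\mathbb C[V]\otimes\mathbf A'$ as in Lemma 2.6. For $t\in\mathfrak k$, let $\mu_t\in\mathbb C[V]$ be its quadratic Hamiltonian. The difference $t'=t-\mu_t$ Poisson commutes with $\mathbb C[V]$. So it lies in $\mathbf A'$, and it generates the action of $t$ there.

By Proposition 3.4, $t'\in\mathfrak m'^2$. Since $\{\mathfrak m',\mathfrak m'\}\subset\mathfrak m'$, the Leibniz rule gives $\{t',\mathfrak m'\}\subset\mathfrak m'^2$. Thus $K^\circ$ acts trivially on $\mathfrak m'/\mathfrak m'^2$, and therefore on $\mathbf A'$.

Semistability depends only on $K^\circ$, so $P=V^{ss}\times\operatorname{Spec}\mathbf A'$. At a point of $V^{ss}\times\{\mathfrak m'\}$ the Poisson bracket has rank $\dim V$. But $P$ is symplectic by Lemma 3.1. Hence the domain $\mathbf A'$ has dimension zero, so $\mathbf A'=\mathbb C$ and $t=\mu_t$.

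The action is faithful because it is free on $P^\circ$. The last assertion follows by taking central fibers in $\mathcal Y=V/\!\!/K$ and $\mathcal X=V^{ss}/K$. ∎

*Proof of Theorem 1.2.* One direction is Proposition 2.1. For the other, every symplectic singularity is formally isomorphic to a conical one at its vertex [XZ, Th. 6.2]. This is our only use of [XZ]. In the conical case, apply Proposition 3.2 and Theorem 3.5. ∎

*Proof of Theorem 1.3.* One direction is again Proposition 2.1. Conversely, a tilting generator made of line bundles on the smooth variety $X$ gives (∗), after discarding repeated summands. So Theorem 3.5 applies. Here $P=P^\circ$, so $K$ acts freely on $V^{ss}$. It is connected because $\mathrm{Pic}\,X$ is torsion-free by Lemma 2.3. ∎

## 4. Comparison to other constructions

### 4.1. All generators on a hypertoric variety

Let $X$ be a smooth hypertoric variety of dimension $2n>0$, presented as in Theorem 3.5. Thus $\mathrm{Pic}\,X=\Pi$ and $\mathcal X=V^{ss}/K$. Since the action is free, every basis of $\Pi_{\mathbb R}$ drawn from the $\beta_i$ is a basis of $\Pi$. Let $b$ be the number of such bases.

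A **circuit** is a primitive cocharacter $\alpha$ of $K$ such that $\alpha^\perp$ is spanned by some of the $\beta_i$. We have $\langle\alpha,\beta_i\rangle\in\{0,\pm1\}$, and we put $n_\alpha=\sum_i|\langle\alpha,\beta_i\rangle|$. The unstable locus has codimension at least two, so $n_\alpha\ge2$.

The zonotope $Z$ is cut out by the inequalities $|\langle\alpha,-\rangle|\le n_\alpha/2$. It is tiled by $b$ unit parallelepipeds, so every window has $b$ elements.

**Lemma 4.1.** *We have $\mathrm{Ext}^{>0}(T_{\mathcal S},T_{\mathcal S})=0$ if and only if condition 1 of Theorem 1.4 holds.*

*Proof.* By the Koszul complex and Nakayama's lemma, vanishing on $X$ and on $\mathcal X$ are equivalent. So we must find which weights occur in $H^{>0}(V^{ss},\mathcal O)$.

The local cohomology along a Kempf–Ness stratum with cocharacter $\lambda$ has $\lambda$-weights at most $-\sum_i|\langle\lambda,\beta_i\rangle|$. Hence no weight in the interior of $2Z$ occurs, as in [HLS].

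Conversely, let $\alpha$ be a circuit with $\langle\alpha,\theta\rangle>0$. Invert the invariants $x_iy_i$ for which $\langle\alpha,\beta_i\rangle=0$. The unstable locus is then defined by the $n_\alpha$ coordinates of $\alpha$-weight 1. So the localization of $H^{n_\alpha-1}(V^{ss},\mathcal O)$ contains all monomials with negative exponents in these coordinates and arbitrary exponents in the inverted ones. Every weight $\chi$ with $\langle\alpha,\chi\rangle\le-n_\alpha$ therefore occurs. ∎

To prove generation we use the Sauer–Shelah–Pajor inequality and its case of equality, the lopsided sets of [BCDK]. We include the short proofs.

A set $F\subset\{0,1\}^m$ **shatters** $J\subset\{1,\dots,m\}$ if it surjects onto $\{0,1\}^J$. Let $e(F)$ be the number of shattered sets minus $|F|$. Let $F_0,F_1\subset\{0,1\}^{m-1}$ be the two slices of $F$ in the last coordinate. Let $Q(F)$ be the union of the faces of $[0,1]^m$ whose vertices all lie in $F$.

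**Lemma 4.2.** *We have $e(F)\ge e(F_0)+e(F_1)\ge0$. If $e(F)=0$ and $F\ne\emptyset$, then $Q(F)$ is contractible.*

*Proof.* A set $J$ shattered by $F_0$ or $F_1$ is shattered by $F$. If both shatter it, then $F$ also shatters $J\cup\{m\}$. This gives the inequalities, by induction on $m$.

Next, the sets not containing $m$ which $F$ shatters are exactly those shattered by $F_0\cup F_1$. If $F_0\cap F_1$ shatters $J$, then $F$ shatters $J\cup\{m\}$. Hence
$$e(F)=e(F_0\cup F_1)+e(F_0\cap F_1)+\#\{J: F\text{ shatters }J\cup\{m\},\ F_0\cap F_1\text{ does not shatter }J\}.$$

Let $e(F)=0$. If one slice is empty, we conclude by induction. Otherwise $F$ shatters $\{m\}$, and taking $J=\emptyset$ shows that $F_0\cap F_1\neq\emptyset$. By induction $Q(F_0)$, $Q(F_1)$ and $Q(F_0\cap F_1)$ are contractible. The space $Q(F)$ is obtained by joining the first two by a cylinder on the third. ∎

We apply this to finite subsets of $\mathbb Z^N$, recording for each point the side of each hyperplane $a_i=c+\frac12$ on which it lies. A shattered set is then a pair $(J,c)$ with $J\subset\{1,\dots,N\}$ and $c\in\mathbb Z^J$. The complex $Q(F)$ is the union of the unit cubes with vertices in $F$.

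Let $\beta\colon\mathbb Z^N\to\Pi$ send the standard basis to the $\beta_i$. Its kernel $\Gamma$ has rank $n$. Put $\Xi=\beta^{-1}(\mathcal S)$. A **box** is a product of finite intervals in $\mathbb Z^N$.

**Lemma 4.3.** *If condition 1 holds and $|\mathcal S|=b$, then $e(\Xi\cap\square)=0$ for every box $\square$.*

*Proof.* Suppose that a subset of $\Xi$ shatters $(J,c)$. We claim that the coordinates $a_i$, for $i\in J$, are linearly independent on $\Gamma$. Otherwise some circuit $\alpha$ has $\langle\alpha,\beta_i\rangle=0$ for all $i\notin J$. Two points $a,a'\in\Xi$ in suitable opposite orthants would then satisfy $\langle\alpha,\beta(a-a')\rangle\ge n_\alpha$, against condition 1.

Thus $|J|\le n$. There are $b$ possible sets $J$ of size $n$, and for each of them the projection $p_J\colon\Gamma\to\mathbb Z^J$ is an isomorphism.

Let $\square_\rho=[-\rho,\rho]^N$, and write $|\Gamma\cap\square_\rho|=\nu\rho^n+O(\rho^{n-1})$. Then
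$$|\Xi\cap\square_\rho|=b\nu\rho^n+O(\rho^{n-1}).$$
The pairs with $|J|<n$ shattered by $\Xi\cap\square_\rho$ number $O(\rho^{n-1})$.

If $(J,c)$ is shattered and $|J|=n$, then $c+(\frac12,\dots,\frac12)$ lies in the convex hull of the projection of $\Xi\cap\square_\rho$. Since $\Xi$ is within bounded distance of $\Gamma$, it follows that $p_J^{-1}(c)\in\square_{\rho+O(1)}$. So there are at most $b\nu\rho^n+O(\rho^{n-1})$ such pairs. We conclude that
$$e(\Xi\cap\square_\rho)=O(\rho^{n-1}).$$

Now let $k$ exceed the side lengths of $\square$. Cut $\square_\rho$ along all hyperplanes bounding the translates of $\square$ by $k\mathbb Z^N$. Among the pieces are at least a positive constant times $\rho^n$ translates of $\square$ by elements of $\Gamma$. By Lemma 4.2, each contributes $e(\Xi\cap\square)$ to a lower bound for $e(\Xi\cap\square_\rho)$. Hence $e(\Xi\cap\square)=0$. ∎

*Proof of Theorem 1.4.* Suppose $T_{\mathcal S}$ is a tilting generator. Lemma 4.1 gives condition 1. The endomorphism algebra is nonnegatively graded of finite global dimension, with degree zero part $\mathbb C^{\mathcal S}$. So $K_0(X)\cong\mathbb Z^{\mathcal S}$, which is condition 2. Applied to the window of Proposition 2.1, this also shows that $\operatorname{rk}K_0(X)=b$.

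Conversely, assume conditions 1 and 2. We first show that
$$\tilde\Lambda=\bigoplus_{\chi,\chi'\in\mathcal S}\mathbb C[V]_{\chi'-\chi}$$
has finite global dimension, using a cellular resolution in the style of [BS].

Give the monomial $x^py^q$ the multidegree $p-q\in\mathbb Z^N$. For $a\in\mathbb Z^N$, let $M(a)$ be the span of the monomials whose multidegree lies in $a-\Xi$. This is a $\tilde\Lambda$-module, and it is projective if $a\in\Xi$.

Fix $a$. For a unit cube $\sigma$ with vertices in $\Xi$, let $f(\sigma)$ be its vertex farthest from $a$. Let $m_\sigma$ be the monomial of least degree with multidegree $a-f(\sigma)$. The monomials of $M(a)$ divisible by $m_\sigma$ span the projective submodule $m_\sigma M(f(\sigma))$. If $\tau$ is a face of $\sigma$, then $m_\tau$ divides $m_\sigma$. So the cellular boundary maps define a complex
$$\cdots\to\bigoplus_{\dim\sigma=1}m_\sigma M(f(\sigma))\to\bigoplus_{\dim\sigma=0}m_\sigma M(f(\sigma))\to M(a)\to0.\tag{4.1}$$

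As a complex of vector spaces, (4.1) is a direct sum over the monomials $x^py^q\in M(a)$. Such a monomial is divisible by $m_\sigma$ exactly when $\sigma$ lies in the box
$$\square=\prod_i[a_i-p_i,\ a_i+q_i].$$
Its summand is therefore the augmented chain complex of $Q(\Xi\cap\square)$. The set $\Xi\cap\square$ contains $a-p+q$, so this summand is exact by Lemmas 4.2 and 4.3.

Thus every $M(a)$ has projective dimension at most $N$. The Koszul complex of $0\in V$ gives each graded simple $\tilde\Lambda$-module a finite resolution by sums of modules $M(a)$. Hence $\tilde\Lambda$ has finite global dimension.

By Lemma 4.1, $T_{\mathcal S}$ has no higher self-extensions on $\mathcal X$, which is smooth with trivial canonical bundle. The first paragraph of the proof of Lemma 3.1 therefore applies on $\mathcal X$. It shows that every skyscraper sheaf lies in the subcategory generated by $T_{\mathcal S}$. A bounded complex orthogonal to all skyscrapers is zero, so $T_{\mathcal S}$ is a tilting generator on $\mathcal X$.

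Its restriction to $X$ generates by adjunction, and has no higher self-extensions by Lemma 4.1. So it is a tilting generator on $X$.

Finally, grade $\mathrm{End}(T_{\mathcal S})$ by polynomial degree. It is an NCCR with semisimple degree zero part, and its canonical module is generated in degree $2n=\dim X$. By the criterion of [ŠV, §4], such an algebra is Koszul. ∎

### 4.2. Comparison to Kaledin

On a hypertoric variety, Kaledin's method [MW] and the method of [HLS, ŠV] both produce bundles $T_{\mathcal S}$ with $\mathcal S$ a window. The class of windows is preserved by duality and by tensoring with line bundles.

**Proposition 4.4.** *There is a smooth hypertoric variety with a tilting generator $T_{\mathcal S}$ such that $\mathcal S$ is not a window.*

*Proof.* Let $\Pi=\{z\in\mathbb Z^6:\sum z_i=0\}$, and let the $\beta$'s be the vectors $e_i-e_j$ for $i<j$, each taken twice. The circuits are the functions $z(I)=\sum_{i\in I}z_i$ for proper nonempty subsets $I$, with $n_I=2|I|(6-|I|)$.

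The zonotope $Z$ is a lattice permutohedron with facets $z(I)=n_I/2$. Its faces correspond to ordered set partitions $(I_1,\dots,I_k)$. Such a face lies on the facets indexed by the proper initial unions $I_1\cup\dots\cup I_j$. Reordering the blocks translates the face by a lattice vector.

Choose signs $\sigma(I)=-\sigma(I^c)$ so that no partition into three blocks has all three signs equal. Let $\mathcal S_\sigma$ be the set of lattice points of $Z$ lying on no facet of negative sign. One facet from each opposite pair has been removed, so condition 1 holds.

To count $\mathcal S_\sigma$, place the $k$ blocks of a partition around a circle. For two gaps $u,v$ between blocks, write $u\to v$ if the union of the blocks clockwise from $u$ to $v$ is positive. This tournament has no 3-cycle, so it has exactly one source. Thus exactly $(k-1)!$ orderings of the blocks give a face lying on no negative facet.

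Each lattice point lies in the relative interior of one face, so $|\mathcal S_\sigma|$ does not depend on $\sigma$. Taking $\sigma(I)=\operatorname{sign}\delta(I)$ for a small generic $\delta$ gives a window. Hence $|\mathcal S_\sigma|=b$ for every $\sigma$, and $T_{\mathcal S_\sigma}$ is a tilting generator by Theorem 1.4.

Now let $\delta_0=(1,1,3,3,-4,-4)$, and put $\sigma(I)=\operatorname{sign}\delta_0(I)$ whenever $\delta_0(I)\ne0$. The remaining sets are
$$\{1,3,5\},\quad\{1,4,6\},\quad\{2,3,6\},\quad\{2,4,5\}$$
and their complements. Declare these four positive and their complements negative. Three blocks of equal sign would all have $\delta_0$-sum zero, hence three elements each, which is impossible. So $\sigma$ is an allowed choice.

For each of the four sets $I$, the point equal to $3$ on $I$ and $-3$ off $I$ lies on the facet $z(I)=9$ and on no other. It therefore belongs to $\mathcal S_\sigma$. If $\mathcal S_\sigma$ lay in the interior of $\delta+Z$, we would get $\delta(I)>0$ for all four sets. But each index occurs in exactly two of them, so these four numbers sum to zero. ∎
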